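\documentclass[envcountsect,envcountsame,runningheads]{llncs}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\CF}{\mathcal F}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\signs}{\{\pm1\}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\fro}[1]{\|#1\|_{\mathrm F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}

\begin{document}
\title{Mixed-Integer Programs for Stable Set and Knapsack Need Linearly Many Integer Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
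\titlerunning{Linear lower bounds for MIP formulations}
\institute{}
\maketitle

\begin{abstract}
The textbook mixed-integer programs for the stable set problem on $n$ nodes and the knapsack problem on $n$ items have $n$ integer variables.
We show that this number cannot be reduced by more than a constant factor:
there are bounded-degree graphs and knapsack instances for which every formulation of size at most $2^{cn}$ has at least $cn$ integer variables, where $c>0$ is a constant.
The previous bound, due to Schade, Sinha \& Weltge, was $\Omega(n/\log^2 n)$ integer variables for formulations of size below $2^{cn/\log n}$.

Our bound also holds if semidefinite constraints are allowed and, for stable set, if the formulation is only accurate up to a constant factor.
In particular, there are stable set and knapsack polytopes of extension complexity $2^{\Omega(n)}$.
The proof writes matrix-valued functions as approximate sums of squares, using a gadget of constant size, and enforces integrality by combining the theorems of Doignon and of Yao \& Yao.
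\end{abstract}

\section{Introduction}

One combinatorial optimization problem can have many formulations as a mixed-integer program (MIP), and they may differ widely in the number of integer variables.
For example, the usual formulation of the matching problem on $n$ nodes has an integer variable for every edge, whereas $O(n)$ integer variables are enough for a formulation of polynomial size~\cite{CWZ}.
We ask whether any such saving is possible for the \emph{stable set problem} in an $n$-node graph $H$,
\begin{equation}
  \label{eqStable}
  \max\left\{ w^\intercal x : x \in \{0,1\}^{V(H)},\ x_u + x_v \le 1 \text{ for all } \{u,v\} \in E(H) \right\},
\end{equation}
or for the \emph{knapsack problem} with item sizes $a \in \R^n_{\ge 0}$ and capacity $B$,
\begin{equation}
  \label{eqKnapsack}
  \max\left\{ w^\intercal x : x \in \{0,1\}^n,\ a^\intercal x \le B \right\}.
\end{equation}

We work in the model of Schade, Sinha \& Weltge~\cite{SSW}.
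A problem is given by a family $\CF$ of feasible subsets of a finite set $\CV$, and for weights $w \in \R^{\CV}$ we write $\opt(w) = \max_{S \in \CF} w(S)$.
Consider a polyhedron $Q \subseteq \R^q$ with $m$ facets, an affine map $\sigma : \R^q \to \R^k$, and the set
\[
  \Gamma(Q,\sigma) = \{ u \in Q : \sigma(u) \in \Z^k \}.
\]
The pair $(Q,\sigma)$ is a \emph{MIP formulation} of \emph{size} $m$ with $k$ \emph{integer variables} if there are points $u_S \in \Gamma(Q,\sigma)$, one for each $S \in \CF$, such that every $w$ admits an affine function $c_w$ with
\begin{equation}
  \label{eqDef}
  c_w(u_S) = w(S) \text{ for all } S \in \CF, \qquad
  c_w(u) \le \opt(w) \text{ for all } u \in \Gamma(Q,\sigma).
\end{equation}
The formulation may thus be tailored to the graph or to the item sizes, but not to the weights.

We also allow two relaxations of this notion.
In a \emph{semidefinite} MIP formulation of size $m$, the set $Q$ is described by linear equations and a constraint $L(u) \succeq 0$, where $L$ is an affine map into the symmetric $m \times m$ matrices.
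Polyhedra correspond to diagonal $L$.
In an \emph{$\alpha$-approximate} formulation, \eqref{eqDef} is required only for $w \ge 0$, and with $\alpha \cdot \opt(w)$ in place of $\opt(w)$.

Lower bounds on $k$ were first proved by Hildebrand, Weismantel \& Zenklusen~\cite{HWZ}, for the matching and traveling salesman problems.
Cevallos, Weltge \& Zenklusen~\cite{CWZ} gave a general method, which yields $k = \Omega(\sqrt n/\log n)$ for small formulations of stable set and knapsack.
Schade, Sinha \& Weltge~\cite{SSW} raised this to $k = \Omega(n/\log^2 n)$ for sizes below $2^{cn/\log n}$, and we know of no later improvement.
We remove all logarithmic factors.

\begin{theorem}
  \label{thmMain}
  There is a constant $c > 0$ such that for every sufficiently large $n$ there are an $n$-node graph of bounded degree and an $n$-item knapsack instance for which every MIP formulation of size at most $2^{cn}$ has at least $cn$ integer variables.
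  The same is true for semidefinite MIP formulations.
\end{theorem}

Both parameters are optimal up to the value of $c$.
Indeed, \eqref{eqStable} and~\eqref{eqKnapsack} have polynomial size and $n$ integer variables, and taking convex combinations of all feasible sets gives size at most $2^n$ without integer variables.
The knapsack bound follows from the stable set bound by a known reduction, and the stable set bound is the case $\alpha = 1$ of the next theorem.

\begin{theorem}
  \label{thmApprox}
  There is a constant $C \ge 1$ such that for all $\alpha \ge 1$ and $n \ge (2\alpha)^C$ there is an $n$-node graph of maximum degree at most $(2\alpha)^C$ with the following property.
  If its stable set problem has an $\alpha$-approximate semidefinite MIP formulation of size $m$ with $k$ integer variables, then
  \[
    \max\{k, \log_2 m\} > \frac{n}{(2\alpha)^C}.
  \]
\end{theorem}

A polynomial loss in $\alpha$ is unavoidable: cutting the node set into $\lfloor \alpha \rfloor$ nearly equal parts and describing each part exactly gives an $\alpha$-approximate formulation with $k=0$ and $\log_2 m = O(n/\alpha + \log \alpha)$.

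For $k=0$, Theorem~\ref{thmApprox} gives bounded-degree graphs whose stable set polytopes need extended formulations of size $2^{\Omega(n)}$, even to be approximated within a fixed constant factor.
G\"o\"os, Jain \& Watson~\cite{GJW} proved the bound $2^{\Omega(n/\log n)}$ for exact linear formulations, and \cite{SSW} extended it to the factor $1+\varepsilon/n$.
The bound $2^{\Omega(n)}$ was conjectured in~\cite{GJW} for the graphs considered there; we obtain it for a different family.
Standard reductions also improve the bound $\Omega(n/\log n)$ of~\cite{CWZ} for two further problems.

\begin{corollary}
  \label{corCutTSP}
  There is a constant $c>0$ such that, for large $n$, every semidefinite MIP formulation of size at most $2^{cn}$ for the maximum cut problem or the traveling salesman problem on $K_n$ has at least $cn$ integer variables.
\end{corollary}

The two logarithms in~\cite{SSW} have different origins.
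One is inherited from~\cite{GJW}, where many edge-disjoint paths have to be routed through a graph of constant degree.
The other comes from~\cite{CWZ}, where a MIP formulation is converted into a $(1+\varepsilon)$-approximate linear one that is larger by a factor of $(1+k/\varepsilon)^{O(k)}$.
Because of this factor, even an optimal bound on extended formulations would only give $k = \Omega(n/\log n)$ by that route.

We avoid the first logarithm by lifting a sum-of-squares lower bound for parity equations~\cite{Grigoriev,Schoenebeck} with a gadget of constant size.
Lifting lower bounds from hierarchies to general formulations is due to Chan, Lee, Raghavendra \& Steurer~\cite{CLRS} and, in the semidefinite case, to Lee, Raghavendra \& Steurer~\cite{LRS}, whose pseudo-densities we use.
There has been strong recent progress in this direction.
A preprint of OpenAI~\cite{OpenAI} shows that positively shifted slack matrices of the perfect matching polytope of $K_n$ have positive semidefinite rank $2^{\Omega(n)}$.
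Kothari \& Lin~\cite{KL} prove lower bounds of $2^{\widetilde\Omega(n)}$ on semidefinite relaxations of constraint satisfaction problems, by factoring smoothed matrix-valued functions with the help of matrix square roots.
Our Proposition~\ref{propSmooth} is a statement of the same kind.
We do not claim the use of square roots as new, and the case $k=0$ of our results may well be accessible to the methods of these two papers, whose bounds concern formulations without integer variables.

The second logarithm is removed by Proposition~\ref{propCells}, which replaces the conversion of~\cite{CWZ} and handles $k$ integer variables at a cost of only $2^{O(k)}$.
It combines integer centerpoints~\cite{Doignon,BO} with Yao--Yao partitions~\cite{YY,Lehec}.
Such partitions were used earlier by Alon et al.~\cite{APPRS} to find large sets of points and halfspaces with a constant sign pattern.
Our argument relies on instances with a constant integrality gap.
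For this reason it does not apply to the matching problem, where the gap between $\Omega(n/\log n)$ and $O(n)$ integer variables~\cite{CWZ} remains open.

\paragraph{Structure.}
Section~\ref{secInstances} constructs the graphs and reduces Theorem~\ref{thmApprox} to a statement about them, Theorem~\ref{thmKey}.
Section~\ref{secStrategy} outlines the proof of that statement, Section~\ref{secPrelim} collects the tools, and Section~\ref{secProof} contains the proof.
The reductions to knapsack, maximum cut and the traveling salesman problem are in Appendix~\ref{secReductions}, and a routine probabilistic construction is in Appendix~\ref{secSystem}.

\section{Instances}
\label{secInstances}

\subsection{A system of parity equations}

Let $V$ be a set of variables with values in $\signs$.
For $S \subseteq V$ and $z \in \signs^V$ put $\chi_S(z) = \prod_{v \in S} z_v$.
We consider a system of equations
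\[
  \chi_{\partial e}(z) = b_e \qquad (e \in E),
\]
where $\partial e \subseteq V$ and $b \in \signs^E$.
For $T \subseteq E$, let $\partial T$ be the symmetric difference of the sets $\partial e$ with $e \in T$.
Note that $\partial(T \sd T') = \partial T \sd \partial T'$.
The following lemma is standard and is proved in Appendix~\ref{secSystem}.

\begin{lemma}
  \label{lemSystem}
  There is a constant $0 < \delta \le 1/400$ such that for every positive multiple $N$ of $100$ there is a system with $|E| = N$ and $|V| \le N/50$ that satisfies the following, where $d = \lfloor \delta N \rfloor$.
  \begin{enumerate}
    \item[(a)] Each set $\partial e$ has at most $4$ elements, and each variable lies in at most $400$ of these sets.
    \item[(b)] $|\partial T| \ge |T|$ for all $T \subseteq E$ with $|T| \le 4d$.
    \item[(c)] No $z \in \signs^V$ satisfies more than $0.6N$ equations.
  \end{enumerate}
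\end{lemma}

To amplify the gap in~(c) we use walks in an expander.
There is a constant $\Delta$ such that for all large $N$ there is a $\Delta$-regular multigraph $G$ on the node set $E$ whose nontrivial eigenvalues have absolute value at most $\Delta/100$ (take a power of a constant-degree expander with loops, see~\cite{HLW}).
Fix $t \ge 1$ and let $\CW$ be the set of the $N\Delta^{t-1}$ walks in $G$ with $t$ nodes.
For $T \subseteq E$, let $\omega(T)$ be the fraction of these walks that stay in $T$.
By a theorem of Alon, Feige, Wigderson \& Zuckerman~\cite{AFWZ} (see~\cite[Thm.~3.9]{HLW}), a set $T$ of density $\rho = |T|/N > 0.06$ satisfies $\rho(\rho - 0.02)^{t-1} \le \omega(T) \le \rho(\rho+0.02)^{t-1}$.
As $\omega$ is monotone, we get
\begin{equation}
  \label{eqWalks}
  \omega(T) \le 0.62^t \ \text{ if } |T| \le 0.6N, \qquad
  \omega(T) \ge 0.97^t \ \text{ if } |T| \ge 0.99N.
\end{equation}
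Let $\val(z) = \omega(\{e \in E : \chi_{\partial e}(z) = b_e\})$ be the fraction of walks all of whose equations are satisfied by $z$.
Then $0 \le \val(z) \le 0.62^t$ for every $z$.

\subsection{Gadget and graph family}

Define the constants $\lambda = \lceil 2^{24/\delta} \rceil$ and $s = \lambda^4$.
We replace each variable by $s$ copies and use a pointer to select one of them.
That is, we set
\[
  \CX = \signs^{V \times [s]}, \qquad \CY = [s]^V, \qquad
  x_y = (x_{v,y_v})_{v \in V} \in \signs^V
\]
for $x \in \CX$ and $y \in \CY$.

The graph $H$ is a conflict graph of partial assignments, as in~\cite{FGLSS,GJW,SSW}.
For $W \in \CW$, let $V_W$ be the set of the at most $4t$ variables that occur in the equations on $W$.
The nodes of $H$ are the pairs $(W,\varphi)$ with $W \in \CW$ and $\varphi \in \signs^{V_W \times [s]}$.
Two nodes are adjacent if their partial assignments disagree in a coordinate on which both are defined.
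Every $x \in \CX$ yields a stable set
\[
  S_x = \{ (W, x|_{V_W \times [s]}) : W \in \CW \},
\]
and every stable set of $H$ is contained in some $S_x$.

The graph has at most $N \Delta^{t-1} 2^{4st}$ nodes.
Each equation lies on at most $t\Delta^{t-1}$ walks, so all degrees are at most $4t \cdot 400 \cdot t\Delta^{t-1} \cdot 2^{4st}$.
Hence there is a constant $C_0 \ge 2$ such that $H$ has at most $C_0^t N$ nodes and maximum degree at most $C_0^t$.

\subsection{Weights}

For $y \in \CY$, let $w_y(W,\varphi) = 1/|\CW|$ if $(\varphi_{v,y_v})_{v \in V_W}$ satisfies all equations on $W$, and let $w_y(W,\varphi) = 0$ otherwise.
Then
\begin{equation}
  \label{eqWeights}
  w_y(S_x) = \val(x_y) \text{ for all } x \in \CX, \qquad \text{and so} \qquad \opt(w_y) \le 0.62^t.
\end{equation}
We will show that a small formulation with few integer variables must overestimate one of these optima.

\begin{theorem}
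  \label{thmKey}
  Let $N$ be a sufficiently large multiple of $100$ and let $1 \le t \le d$.
  Let $Q \subseteq \R^q$ be described by linear equations and a semidefinite constraint $L(u) \succeq 0$ of size $m \le 2^N$, and let $\sigma : \R^q \to \R^k$ be affine with $k \le N$.
  Suppose that the points $u_x \in \Gamma(Q,\sigma)$ and the affine functions $c_y$ satisfy $c_y(u_x) = \val(x_y)$ for all $x \in \CX$ and $y \in \CY$.
  Then there are $y \in \CY$ and $u \in \Gamma(Q,\sigma)$ with $c_y(u) \ge 0.95^t$.
\end{theorem}

\subsection{Choice of $N$ and $t$}

Let us derive Theorem~\ref{thmApprox}.
Given $\alpha$, let $t \ge 1$ be the least integer with $1.5^t \ge \alpha$.
Then $t \le 2\log_2(2\alpha)$, so $C_0^t \le (2\alpha)^{C_1}$ for $C_1 = 2 \log_2 C_0$.
Let $N$ be the largest multiple of $100$ with $C_0^t N \le n$.
If $C$ is a large enough constant and $n \ge (2\alpha)^C$, then $N$ is large enough for Theorem~\ref{thmKey}, and we have $t \le d$ and $N \ge n/(2\alpha)^C$.
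Add isolated nodes of weight zero to $H$ until it has $n$ nodes.

Suppose that this graph has an $\alpha$-approximate semidefinite MIP formulation with $m \le 2^N$ and $k \le N$.
By~\eqref{eqWeights}, Theorem~\ref{thmKey} applies with $u_x = u_{S_x}$ and $c_y = c_{w_y}$.
It gives
\[
  0.95^t \le \alpha \cdot \opt(w_y) \le 1.5^t \cdot 0.62^t = 0.93^t,
\]
a contradiction.
Hence $\max\{k,\log_2 m\} > N \ge n/(2\alpha)^C$.

\section{Proof strategy}
\label{secStrategy}

\subsection{Pseudo-densities}

The point $u$ in Theorem~\ref{thmKey} will be an affine combination of the points $u_x$.
Some coefficients have to be negative, because every $u_x$ has objective value at most $0.62^t$.
They are derived from the functions
\begin{equation}
  \label{eqDensity}
  D_\beta(z) = \sum_{T \subseteq E,\ |T| \le 3d} \chi_T(\beta)\, \chi_{\partial T}(z) \qquad (\beta \in \signs^E),
\end{equation}
where $\chi_T(\beta) = \prod_{e \in T} \beta_e$.
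When tested against sums of squares of low-degree polynomials, $D_\beta$ behaves like a probability density supported on the solutions of the system with right-hand side $\beta$.
This is so even if that system has no solution.

The matrix $L(u_x)$ is an arbitrary positive semidefinite function of $x$.
However, for a suitable $y$, its conditional expectation given $x_y = z$ is exponentially close to a low-degree sum of squares in $z$.
Thus the combination of the $u_x$ with coefficients proportional to $D_b(x_y)$ is almost in $Q$, and it appears to satisfy all equations.
Without integer variables, a small correction would finish the proof.

\subsection{Cells}

It remains to make $\sigma(u)$ integral.
Since $y$ is chosen after the functions that we want to approximate, we need to prepare for this without knowing $y$.
We fix an integer point $\zeta^*$ and $2^{O(k)}$ subsets $A_i \subseteq \CX$ of density at least $4^{-k}$, each equipped with $k$ nonnegative functions.
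These \emph{cells} surround $\zeta^*$ in the following sense.
Take, for every $i$, any affine combination $u_i$ of the points $u_x$ with $x \in A_i$ whose coefficients also give nonnegative values to the $k$ functions of the cell.
Then $\zeta^*$ lies in the convex hull of the points $\sigma(u_i)$.

\subsection{Main argument}

We collect $L(u_x)$ and the functions of all cells in one block-diagonal matrix of order $2^{O(k)}(m+k+1)$, and choose $y$ for this matrix.
We would then like to use the coefficients $D_b(x_y)$ inside each cell.
This can fail, as their sum over a cell may vanish.
By polynomial interpolation, the sum is large enough after replacing $b$ by some $\beta_i$ that differs from $b$ in at most $N/100$ entries.
By~\eqref{eqWalks}, the objective value is then still about $0.97^t$ or more.
In this way each cell gives a point $u_i \in Q$ of large objective value, and a convex combination of these points is mapped to $\zeta^*$.

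\section{Preliminaries}
\label{secPrelim}

\subsection{Notation}

Expectations are taken with respect to the uniform distribution unless another one is indicated.
For $f : \signs^V \to \R$ we write $\hat f(S) = \BE_z[f(z)\chi_S(z)]$, and $f$ has degree at most $j$ if $\hat f(S) = 0$ whenever $|S| > j$.

We denote by $\Sym^p$ the symmetric $p \times p$ matrices, by $\Sym^p_+$ the positive semidefinite ones, and by $\oplus$ the block-diagonal sum.
The Frobenius norm $\fro{\cdot}$ bounds the operator norm from above, and on $\Sym^p_+$ it is at most the trace.
A function $F : \signs^V \to \Sym^p$ is a \emph{$d$-sum of squares} if
\[
  F(z) = \sum_{|S|,|S'| \le d} \chi_S(z) \chi_{S'}(z)\, K[S,S']
\]
for a positive semidefinite matrix $K$ with $p \times p$ blocks $K[S,S']$.
All entries of such a function have degree at most $2d$.
For $M : \CX \to \Sym^p$ and $y \in \CY$ we put
\[
  M_y(z) = \BE_x[M(x) \mid x_y = z].
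\]
Since $x_y$ is uniformly distributed, $\BE_x[f(x_y) M(x)] = \BE_z[f(z) M_y(z)]$ for every real function $f$.

\subsection{Two theorems from convexity}

\begin{theorem}[Doignon~\cite{Doignon}]
  \label{thmDoignon}
  Consider a finite family of convex sets in $\R^k$.
  If every subfamily of at most $2^k$ sets has a common integer point, then so does the whole family.
\end{theorem}

We use the theorem of Yao \& Yao~\cite{YY} in the form proved by Lehec~\cite[Thm.~3 and Sect.~2]{Lehec}.

\begin{theorem}[Yao--Yao]
  \label{thmYY}
  Let $\mu$ be a finite Borel measure on $\R^k$ that vanishes on all affine hyperplanes.
  There are a point $o \in \R^k$ and $2^k$ sets of the form $o + \cone(v_1,\dots,v_k)$, each of measure $2^{-k}\mu(\R^k)$, such that every affine function $\ell$ with $\ell(o) \ge 0$ is nonnegative on at least one of these sets.
\end{theorem}

\subsection{Rescaling}

The next lemma is the optimal design argument of Kiefer \& Wolfowitz~\cite{KW}.
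It plays the role that the rescaling of~\cite{BDP} plays in other lower bounds for semidefinite formulations.

\begin{lemma}
  \label{lemRescale}
  Let $A$ be a finite nonempty set and $P : A \to \Sym^p_+$.
  There are $p' \le p$, a map $\tilde P : A \to \Sym^{p'}_+$ and a probability distribution $\pi$ on $A$ such that $\sum_x \pi(x) \tilde P(x) = I$, $\tr \tilde P(x) \le p$ for all $x \in A$, and
  \[
    \sum\nolimits_x a(x) \tilde P(x) \succeq 0 \iff \sum\nolimits_x a(x) P(x) \succeq 0 \qquad \text{for all } a \in \R^A.
  \]
\end{lemma}
\begin{proof}
  Restrict all matrices $P(x)$ to the orthogonal complement of their common kernel, and let $p'$ be its dimension.
  If $p'=0$ there is nothing to show.
  Otherwise their average is positive definite.
  Choose $\pi$ so that $\bar P = \sum_x \pi(x)P(x)$ has maximum determinant.
  The derivative of $\log\det((1-\tau)\bar P + \tau P(x))$ at $\tau = 0$ equals $\tr(\bar P^{-1}P(x)) - p'$, and it cannot be positive.
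  So $\tilde P(x) = \bar P^{-1/2} P(x) \bar P^{-1/2}$ is as required. \qed
\end{proof}

\section{Proof of Theorem~\ref{thmKey}}
\label{secProof}

We state three propositions, deduce the theorem from them, and then prove them in turn.
We may assume $k \ge 1$ by adding an integer variable that is identically zero.
We also assume $\delta N \ge 1$, so that $d \ge \delta N/2$ and $\lambda^d \ge 2^{12N}$.

\begin{proposition}
  \label{propDensity}
  The functions in~\eqref{eqDensity} satisfy $|D_\beta(z)| \le 2^N$ and the following.
  \begin{enumerate}
    \item[(i)] If $F$ is a $d$-sum of squares, then $\BE_z[D_\beta F] \succeq 0$.
    \item[(ii)] If $f : \signs^V \to \R$ has degree at most $2d$, then
    \[
      \BE_z[D_\beta\, f \val] = \omega(\{e : \beta_e = b_e\}) \cdot \BE_z[D_\beta f].
    \]
    \item[(iii)] For every $f : \signs^V \to \R$ there is a $\beta$ that differs from $b$ in at most $3d$ entries and satisfies $|\BE_z[D_\beta f]| \ge 2^{-N} |\BE_z f|$.
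  \end{enumerate}
\end{proposition}

\begin{proposition}
  \label{propSmooth}
  Let $M : \CX \to \Sym^p_+$ satisfy $\tr M(x) \le 2^{4N}$ for all $x$.
  Then there are $y \in \CY$ and a $d$-sum of squares $F$ with $\fro{M_y(z) - F(z)} \le 2^{-7N}$ for all $z$.
\end{proposition}

For the third proposition, fix a map $\zeta : \CX \to \Z^k$.
A \emph{cell} is a pair $(A,h)$ with $A \subseteq \CX$ and $h : A \to \R^k_{\ge 0}$.
It \emph{certifies} an affine function $\ell : \R^k \to \R$ if there are $\kappa_0 \ge 0$ and $\kappa \in \R^k_{\ge 0}$ with
\[
  \ell(\zeta(x)) = \kappa_0 + \kappa^\intercal h(x) \qquad \text{for all } x \in A.
\]

\begin{proposition}
  \label{propCells}
  For every $\zeta : \CX \to \Z^k$ there are a point $\zeta^* \in \Z^k$ and cells $(A_1,h_1),\dots,(A_r,h_r)$ with $r \le (k+1)2^k$ and $|A_i| \ge 4^{-k}|\CX|$ such that every affine function $\ell$ with $\ell(\zeta^*) \ge 0$ is certified by one of these cells.
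\end{proposition}

\paragraph{Choosing $y$.}
Apply Proposition~\ref{propCells} to $\zeta(x) = \sigma(u_x)$.
For $i \in [r]$ and $x \in A_i$ let
\[
  P_i(x) = L(u_x) \oplus \diag(h_i(x)) \in \Sym^{m+k}_+,
\]
and let $\tilde P_i$ and $\pi_i$ be given by Lemma~\ref{lemRescale}.
Define $M(x) = M_1(x) \oplus \dots \oplus M_r(x)$, where $M_i(x) = (1) \oplus \tilde P_i(x)$ if $x \in A_i$, and $M_i(x) = 0$ otherwise.
Since $k \le N$ and $m \le 2^N$,
\[
  \tr M(x) \le (k+1)2^k(m+k+1) \le 2^{4N}.
\]
Let $y$ and $F$ be given by Proposition~\ref{propSmooth}, and put $\theta = 2^{-6N}$.
Using $|D_\beta| \le 2^N$ and Proposition~\ref{propDensity}(i), we obtain for every $\beta$ that
\begin{equation}
  \label{eqAlmostPSD}
  \BE_x[D_\beta(x_y) M(x)] = \BE_z[D_\beta F] + \BE_z[D_\beta (M_y - F)] \succeq -\theta I.
\end{equation}

\paragraph{A point of $Q$ for every cell.}
Fix $i \in [r]$ and let $f_i(z) = \Pr_x[x \in A_i \mid x_y = z]$.
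This is a diagonal entry of $M_y(z)$, and $\BE_z f_i \ge 4^{-k} \ge 2^{-2N}$.
Let $\beta_i$ be the vector that Proposition~\ref{propDensity}(iii) provides for $f_i$, and set
\[
  a_i(x) = \frac{D_{\beta_i}(x_y)}{|\CX|} \quad (x \in A_i), \qquad
  Z_i = \sum_{x \in A_i} a_i(x) = \BE_z[D_{\beta_i} f_i].
\]
Then $|Z_i| \ge 2^{-3N}$.
The $i$-th block of~\eqref{eqAlmostPSD} for $\beta = \beta_i$ reads
\[
  Z_i \ge -\theta \qquad \text{and} \qquad \sum\nolimits_{x \in A_i} a_i(x) \tilde P_i(x) \succeq -\theta I.
\]
As $\theta < 2^{-3N}$, it follows that $Z_i \ge 2^{-3N}$.
Now define
\[
  \bar a_i(x) = \frac{a_i(x) + \theta \pi_i(x)}{Z_i + \theta}, \qquad
  u_i = \sum_{x \in A_i} \bar a_i(x)\, u_x.
\]
The coefficients $\bar a_i(x)$ sum to one, so $u_i$ satisfies the linear equations of $Q$.
Moreover, $\sum_x \pi_i(x)\tilde P_i(x) = I$ gives $\sum_x \bar a_i(x) \tilde P_i(x) \succeq 0$, and hence $\sum_x \bar a_i(x) P_i(x) \succeq 0$.
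Because $L$ is affine, this means that
\begin{equation}
  \label{eqFeasible}
  u_i \in Q \qquad \text{and} \qquad \sum\nolimits_{x \in A_i} \bar a_i(x)\, h_i(x) \in \R^k_{\ge 0}.
\end{equation}

\paragraph{Objective value.}
Let $\gamma_i = \omega(\{e : (\beta_i)_e = b_e\})$.
Since $3d \le N/100$, \eqref{eqWalks} gives $0.97^t \le \gamma_i \le 1$.
Let $F_i$ be the entry of $F$ that corresponds to $f_i$.
It has degree at most $2d$, and $|D_{\beta_i}(f_i - F_i)| \le \theta$ everywhere.
Using $0 \le \val \le 1$ and Proposition~\ref{propDensity}(ii), we get
\begin{align*}
  \sum_{x \in A_i} a_i(x) \val(x_y) = \BE_z[D_{\beta_i} f_i \val]
  &\ge \BE_z[D_{\beta_i} F_i \val] - \theta \\
  &= \gamma_i\, \BE_z[D_{\beta_i} F_i] - \theta \ge \gamma_i Z_i - 2\theta.
\end{align*}
The terms $\theta\pi_i(x)\val(x_y)$ are nonnegative, and therefore
\begin{equation}
  \label{eqValue}
  c_y(u_i) \ge \frac{\gamma_i Z_i - 2\theta}{Z_i + \theta} \ge \gamma_i - \frac{3\theta}{Z_i} \ge 0.97^t - 3 \cdot 2^{-3N} \ge 0.95^t.
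\end{equation}
The last step uses $0.97^t - 0.95^t \ge 0.02 \cdot 0.95^{t-1} \ge 0.02 \cdot 2^{-N}$.

\paragraph{Integrality.}
We claim that $\zeta^* \in \conv\{\sigma(u_1),\dots,\sigma(u_r)\}$.
If not, there is an affine function $\ell$ with $\ell(\zeta^*) \ge 0$ and $\ell(\sigma(u_i)) < 0$ for all $i$.
Some cell $(A_i,h_i)$ certifies $\ell$, and then~\eqref{eqFeasible} yields the contradiction
\[
  \ell(\sigma(u_i)) = \sum_{x \in A_i} \bar a_i(x)\, \ell(\zeta(x)) = \kappa_0 + \kappa^\intercal \sum_{x \in A_i} \bar a_i(x)\, h_i(x) \ge 0.
\]
So some convex combination $u$ of $u_1,\dots,u_r$ has $\sigma(u) = \zeta^* \in \Z^k$.
By~\eqref{eqFeasible} and~\eqref{eqValue}, we have $u \in \Gamma(Q,\sigma)$ and $c_y(u) \ge 0.95^t$.
This proves Theorem~\ref{thmKey}, assuming the three propositions.

\subsection{Proof of Proposition~\ref{propDensity}}

The bound on $|D_\beta|$ holds because~\eqref{eqDensity} has at most $2^N$ terms.
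Parts (i) and (ii) are the argument of Grigoriev~\cite{Grigoriev} and Schoenebeck~\cite{Schoenebeck}.
Both use the following consequence of Lemma~\ref{lemSystem}(b):
\begin{equation}
  \label{eqShort}
  |T| \le 4d \ \text{ and } \ |\partial T| \le 2d \quad \Longrightarrow \quad |T| \le 2d.
\end{equation}

(i) For $S,S' \subseteq V$ of size at most $d$, write $S \sim S'$ if $S \sd S' = \partial T$ for some $T$ with $|T| \le 3d$.
Such a set $T$ has size at most $2d$ by~\eqref{eqShort}.
It is unique, since the symmetric difference of two such sets has size at most $4d$ and is mapped to $\emptyset$ by $\partial$.
Call it $T(S,S')$.
If $S \sim S'$ and $S' \sim S''$, then~\eqref{eqShort} applies to $T(S,S') \sd T(S',S'')$.
Hence $S \sim S''$ and $T(S,S'') = T(S,S') \sd T(S',S'')$.
So $\sim$ is an equivalence relation.

Choose a representative $S_0$ in each class, and let $\varepsilon_S = \chi_{T(S,S_0)}(\beta)$ for $S$ in that class.
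Then $\BE_z[D_\beta \chi_S \chi_{S'}]$ equals $\varepsilon_S\varepsilon_{S'}$ if $S \sim S'$, and $0$ otherwise.
If $K \succeq 0$ is the matrix that represents $F$, we conclude that
\[
  \BE_z[D_\beta F] = \sum_{\text{classes } \mathcal C} \ \sum_{S,S' \in \mathcal C} \varepsilon_S \varepsilon_{S'} K[S,S'] \succeq 0.
\]

(ii) Let $U \subseteq E$ with $|U| \le d$.
Substituting $T' = T \sd U$, we have
\[
  \BE_z[D_\beta f \chi_{\partial U}] = \chi_U(\beta) \sum_{T' :\, |T' \sd U| \le 3d} \chi_{T'}(\beta)\, \hat f(\partial T').
\]
By~\eqref{eqShort}, only sets with $|T'| \le 2d$ contribute, and all sets of that size occur in the sum.
So the sum does not depend on $U$, and $\BE_z[D_\beta f \chi_{\partial U}] = \chi_U(\beta)\, \BE_z[D_\beta f]$.

Now let $U_0$ be the set of equations on a walk, so that $|U_0| \le t \le d$.
The indicator that $z$ satisfies all of them is $\prod_{e \in U_0} \frac12(1 + b_e\chi_{\partial e}(z))$.
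Expanding this product gives
\[
  \BE_z\Big[D_\beta f \prod_{e \in U_0} \frac{1 + b_e\chi_{\partial e}}{2}\Big] = \BE_z[D_\beta f] \cdot \prod_{e \in U_0} \frac{1 + b_e\beta_e}{2}.
\]
Averaging over all walks proves (ii).

(iii) For $\xi \in \{0,1\}^E$, let $\psi(\xi) = \BE_z[D_\beta f]$ with $\beta_e = b_e(1-2\xi_e)$.
By~\eqref{eqDensity}, the average of $\psi$ is $\BE_z f$, and we can write $\psi(\xi) = \sum_{|T| \le 3d} \psi_T \prod_{e \in T} \xi_e$.
Let $\eta$ be the maximum of $|\psi(\xi)|$ over all $\xi$ with at most $3d$ ones.
By M\"obius inversion, $\psi_T$ is a signed sum of the values of $\psi$ at the characteristic vectors of the subsets of $T$.
Thus $|\psi_T| \le 2^{|T|}\eta$, and
\[
  |\BE_z f| = \Big| \sum\nolimits_{|T| \le 3d} 2^{-|T|} \psi_T \Big| \le 2^N \eta. \eqno\squareforqed
\]

\subsection{Proof of Proposition~\ref{propSmooth}}

We first treat a single variable and its $s = \lambda^4$ copies.
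The point of the next lemma is that the coefficient of $z$ can be scaled up by $\lambda$ while the mean squared norm at most doubles.

\begin{lemma}
  \label{lemOneStep}
  Let $P : \signs^s \to \Sym^p_+$.
  There are matrices $K_1,\dots,K_s \in \Sym^{2p}_+$, with $p \times p$ blocks $K_j[a,a']$ for $a,a' \in \{0,1\}$, such that
  \[
    \BE_x[P(x) \mid x_j = z] = \sum_{a,a' \in \{0,1\}} (z/\lambda)^{a+a'} K_j[a,a']
  \]
  for all $j \in [s]$ and $z \in \signs$, and $\BE_j \fro{K_j}^2 \le 2\, \BE_x \fro{P(x)}^2$.
\end{lemma}
\begin{proof}
  Let $\bar P = \BE_x P(x)$ and $\hat P_j = \BE_x[x_j P(x)]$.
  Then $\BE_x[P(x) \mid x_j = z] = \bar P + z \hat P_j$, and this matrix is positive semidefinite for both values of $z$.
  Fix $j$ and define symmetric matrices $U$ and $R$ by $U \pm R = (\bar P \pm \hat P_j)^{1/2}$.
  Squaring shows that
  \[
    U^2 + R^2 = \bar P, \qquad UR + RU = \hat P_j.
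  \]
  Hence the positive semidefinite matrix
  \[
    K_j = \begin{pmatrix} U \\ \lambda R \end{pmatrix} \begin{pmatrix} U & \ \lambda R \end{pmatrix}
        = \begin{pmatrix} U^2 & \lambda UR \\ \lambda RU & \ \lambda^2 R^2 \end{pmatrix}
  \]
  satisfies the required identity.

  To bound its norm we need a special case of an inequality of Birman, Koplienko \& Solomyak~\cite{BKS}, which has a short proof.
  Choose an orthonormal basis in which $R$ is diagonal.
  From $U \pm R \succeq 0$ we get $U_{ll} \ge |R_{ll}|$ for all $l$, and so $|(\hat P_j)_{ll}| = 2|R_{ll}|U_{ll} \ge 2R_{ll}^2$.
  Therefore $\fro{R^2} \le \frac12 \fro{\hat P_j}$.

  The matrices $K_j$ and $U^2 + \lambda^2R^2$ have the same nonzero eigenvalues, so
  \[
    \fro{K_j} = \fro{\bar P + (\lambda^2-1)R^2} \le \fro{\bar P} + \frac{\lambda^2}{2} \fro{\hat P_j}.
  \]
  Squaring, averaging over $j$ and using $s = \lambda^4$, we obtain
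  \[
    \BE_j \fro{K_j}^2 \le 2\fro{\bar P}^2 + \frac12 \sum_{j=1}^s \fro{\hat P_j}^2 \le 2\, \BE_x\fro{P(x)}^2.
  \]
  The last step is Bessel's inequality for the orthonormal functions $1,x_1,\dots,x_s$, applied to each entry of $P$. \qed
\end{proof}

Identify $V$ with $[\nu]$ and write $x = (x^1,\dots,x^\nu)$, where $x^v = (x_{v,j})_{j \in [s]}$.
For $i = 0,\dots,\nu$ we construct a positive semidefinite matrix $K^{(i)}$ with $p \times p$ blocks indexed by pairs of subsets of $[i]$.
It is a function of $y_1,\dots,y_i$ and $x^{i+1},\dots,x^\nu$, and for all $z_1,\dots,z_i \in \signs$ it satisfies
\begin{multline}
  \label{eqInduction}
  \BE\big[M(x) \,\big|\, x_{1,y_1} = z_1, \dots, x_{i,y_i} = z_i,\ x^{i+1},\dots,x^\nu\big] \\
  = \sum_{S,S' \subseteq [i]} \lambda^{-|S|-|S'|} \chi_S(z)\chi_{S'}(z)\, K^{(i)}[S,S'].
\end{multline}
In addition, $\BE\fro{K^{(i)}}^2 \le 2^i\, \BE_x\fro{M(x)}^2$, where the expectation on the left is over all arguments of $K^{(i)}$.

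Start with $K^{(0)} = M(x)$.
Given $K^{(i)}$, fix all its arguments except $x^{i+1}$ and apply Lemma~\ref{lemOneStep} to the resulting function of $x^{i+1}$.
Let $K^{(i+1)}$ be the matrix $K_j$ for $j = y_{i+1}$, where the index $a \in \{0,1\}$ records whether $i+1$ belongs to the subset.
Averaging~\eqref{eqInduction} over all $x^{i+1}$ with $x_{i+1,y_{i+1}} = z_{i+1}$ gives~\eqref{eqInduction} for $i+1$.
Averaging the inequality of the lemma over the fixed arguments gives the norm bound.

The final matrix $K = K^{(\nu)}$ depends only on $y$, and the left-hand side of~\eqref{eqInduction} is $M_y(z)$.
Since $\fro{M(x)} \le \tr M(x) \le 2^{4N}$, we can fix $y$ with $\fro{K} \le 2^{\nu/2}2^{4N}$.
Let $F(z)$ be the part of the sum in~\eqref{eqInduction} with $|S|,|S'| \le d$.
The matrix with blocks $\lambda^{-|S|-|S'|}K[S,S']$ is positive semidefinite, and so is each of its principal submatrices.
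Hence $F$ is a $d$-sum of squares.
Every omitted term has a factor $\lambda^{-|S|-|S'|} \le \lambda^{-d}$, and there are $4^\nu$ blocks in total.
By the Cauchy--Schwarz inequality,
\[
  \fro{M_y(z) - F(z)} \le \lambda^{-d} \sum_{S,S'} \fro{K[S,S']} \le \lambda^{-d}\, 2^{\nu} \fro{K} \le 2^{-12N + 3\nu/2 + 4N}.
\]
This is at most $2^{-7N}$, as $\nu \le N/50$. \qed

\subsection{Proof of Proposition~\ref{propCells}}

The Yao--Yao theorem gives cells around a point that need not be integral.
The following lemma is the version for finite sets that we need.

\begin{lemma}
  \label{lemDiscreteYY}
  For every nonempty $A \subseteq \CX$ there are a point $o_A \in \R^k$ and $2^k$ cells $(B_j,g_j)$ with $B_j \subseteq A$ and $|B_j| \ge 2^{-k}|A|$ such that every affine function $\ell$ with $\ell(o_A) \ge 0$ is certified by one of these cells.
\end{lemma}
\begin{proof}
  For $\tau \in \{1, \frac12, \frac13, \dots\}$, let $\mu^\tau$ be the sum, over $x \in A$, of the uniform probability measures on the closed balls of radius $\tau$ around $\zeta(x)$.
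  Let $o^\tau$ and $C_1^\tau,\dots,C_{2^k}^\tau$ be the point and the cones that Theorem~\ref{thmYY} gives for $\mu^\tau$.
  Every closed halfspace containing $o^\tau$ has positive measure.
  So $o^\tau$ lies in the convex hull of the balls, and the points $o^\tau$ are bounded.

  Let $B_j^\tau$ be the set of those $x \in A$ whose ball meets $C_j^\tau$.
  Then $|B_j^\tau| \ge \mu^\tau(C_j^\tau) = 2^{-k}|A|$.
  For $x \in B_j^\tau$, choose a point $\zeta_j^\tau(x) \in C_j^\tau$ at distance at most $\tau$ from $\zeta(x)$.
  Write it as $o^\tau$ plus a nonnegative combination of the $k$ generators of $C_j^\tau$.
  The coefficients form $k$ nonnegative functions on $B_j^\tau$.
  Scale each of them to have maximum $1$, replacing it by the constant $1$ if it vanishes identically, and let $g_j^\tau : B_j^\tau \to [0,1]^k$ be the result.

  If $\ell(o^\tau) \ge 0$, then $\ell$ is nonnegative on some $C_j^\tau$, and its linear part is nonnegative on the generators of that cone.
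  Hence there are $\kappa_0 \ge 0$ and $\kappa \ge 0$ with
  \begin{equation}
    \label{eqPerturbed}
    \ell(\zeta_j^\tau(x)) = \kappa_0 + \kappa^\intercal g_j^\tau(x) \qquad \text{for all } x \in B_j^\tau.
  \end{equation}
  Each coordinate of $g_j^\tau$ attains the value $1$, so $\kappa_0$ and all entries of $\kappa$ are at most $\max_x \ell(\zeta_j^\tau(x))$.

  Pass to a subsequence $\tau \to 0$ along which every set $B_j^\tau$ equals a fixed set $B_j$, every $g_j^\tau$ converges to some $g_j$, and $o^\tau$ converges to some $o_A$.
  Let $\ell(o_A) \ge 0$.
  The shifted function $\ell + \ell(o_A) - \ell(o^\tau)$ is nonnegative at $o^\tau$, so it satisfies~\eqref{eqPerturbed} for some $j$, with coefficients that stay bounded as $\tau \to 0$.
  Along a further subsequence, $j$ is constant and the coefficients converge.
  In the limit, \eqref{eqPerturbed} says that $(B_j,g_j)$ certifies $\ell$. \qed
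\end{proof}

Call a set $A \subseteq \CX$ \emph{large} if $|A| \ge 2^{-k}|\CX|$, and \emph{small} otherwise.
We choose $\zeta^*$ as an integer centerpoint, cf.~\cite{BO}.
No $2^k$ small sets cover $\CX$.
Hence any $2^k$ of the convex sets $\conv \zeta(\CX \setminus A)$ with $A$ small have a common point of the form $\zeta(x)$, which is integral.
By Theorem~\ref{thmDoignon}, some $\zeta^* \in \Z^k$ lies in all of these convex sets.

We claim that
\[
  \zeta^* \in \conv\{o_A : A \text{ is large}\}.
\]
Otherwise, there is an affine function $\ell$ with $\ell(\zeta^*) < 0$ and $\ell(o_A) \ge 0$ for all large $A$.
Consider $A = \{x \in \CX : \ell(\zeta(x)) < 0\}$.
This set is not small, because $\ell$ is nonnegative on $\conv\zeta(\CX \setminus A)$ and negative at $\zeta^*$.
So $\ell(o_A) \ge 0$, and one of the cells of $A$ from Lemma~\ref{lemDiscreteYY} certifies $\ell$.
That cell is nonempty, so $\ell(\zeta(x)) \ge 0$ for some $x \in A$, which contradicts the definition of $A$.

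By Carath\'eodory's theorem, $\zeta^*$ is a convex combination of the points $o_A$ for at most $k+1$ large sets $A$.
Take all cells that Lemma~\ref{lemDiscreteYY} provides for these sets.
There are at most $(k+1)2^k$ of them, and each has at least $4^{-k}|\CX|$ elements.
If $\ell(\zeta^*) \ge 0$, then $\ell(o_A) \ge 0$ for one of the chosen sets $A$, and one of its cells certifies $\ell$. \qed

\begin{thebibliography}{99}

\bibitem{AFWZ}
Alon, N., Feige, U., Wigderson, A., Zuckerman, D.: Derandomized graph products. Comput. Complexity \textbf{5}, 60--75 (1995)

\bibitem{APPRS}
Alon, N., Pach, J., Pinchasi, R., Radoi\v{c}i\'c, R., Sharir, M.: Crossing patterns of semi-algebraic sets. J. Combin. Theory Ser. A \textbf{111}, 310--326 (2005)

\bibitem{BO}
Basu, A., Oertel, T.: Centerpoints: a link between optimization and convex geometry. SIAM J. Optim. \textbf{27}(2), 866--889 (2017)

\bibitem{BKS}
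Birman, M.S., Koplienko, L.S., Solomyak, M.Z.: Estimates for the spectrum of the difference between fractional powers of two self-adjoint operators. Soviet Math. (Iz. VUZ) \textbf{19}(3) (1975)

\bibitem{BDP}
Bri\"et, J., Dadush, D., Pokutta, S.: On the existence of 0/1 polytopes with high semidefinite extension complexity. Math. Program. \textbf{153}(1), 179--199 (2015)

\bibitem{CWZ}
Cevallos, A., Weltge, S., Zenklusen, R.: Lifting linear extension complexity bounds to the mixed-integer setting. In: SODA 2018. arXiv:1712.02176

\bibitem{CLRS}
Chan, S.O., Lee, J.R., Raghavendra, P., Steurer, D.: Approximate constraint satisfaction requires large LP relaxations. J. ACM \textbf{63}(4) (2016)

\bibitem{Doignon}
Doignon, J.-P.: Convexity in cristallographical lattices. J. Geom. \textbf{3}, 71--85 (1973)

\bibitem{FGLSS}
Feige, U., Goldwasser, S., Lov\'asz, L., Safra, S., Szegedy, M.: Interactive proofs and the hardness of approximating cliques. J. ACM \textbf{43}(2), 268--292 (1996)

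\bibitem{FMPTW}
Fiorini, S., Massar, S., Pokutta, S., Tiwary, H.R., de Wolf, R.: Exponential lower bounds for polytopes in combinatorial optimization. J. ACM \textbf{62}(2) (2015)

\bibitem{GJW}
G\"o\"os, M., Jain, R., Watson, T.: Extension complexity of independent set polytopes. SIAM J. Comput. \textbf{47}(1), 241--269 (2018)

\bibitem{Grigoriev}
Grigoriev, D.: Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. Theoret. Comput. Sci. \textbf{259}, 613--622 (2001)

\bibitem{HWZ}
Hildebrand, R., Weismantel, R., Zenklusen, R.: Extension complexity lower bounds for mixed-integer extended formulations. In: SODA 2017. arXiv:1611.00707

\bibitem{HLW}
Hoory, S., Linial, N., Wigderson, A.: Expander graphs and their applications. Bull. Amer. Math. Soc. \textbf{43}(4), 439--561 (2006)

\bibitem{KW}
Kiefer, J., Wolfowitz, J.: The equivalence of two extremum problems. Canad. J. Math. \textbf{12}, 363--366 (1960)

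\bibitem{KL}
Kothari, P.K., Lin, A.D.: Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300 (2026)

\bibitem{LRS}
Lee, J.R., Raghavendra, P., Steurer, D.: Lower bounds on the size of semidefinite programming relaxations. In: STOC 2015

\bibitem{Lehec}
Lehec, J.: On the Yao--Yao partition theorem. Arch. Math. \textbf{92}(4), 366--376 (2009). arXiv:1011.2123

\bibitem{OpenAI}
OpenAI: Exponential PSD rank of positively shifted matching matrices. Preprint, \url{github.com/openai/math} (October 2026)

\bibitem{PV}
Pokutta, S., Van Vyve, M.: A note on the extension complexity of the knapsack polytope. Oper. Res. Lett. \textbf{41}(4), 347--350 (2013)

\bibitem{SSW}
Schade, J., Sinha, M., Weltge, S.: Lower bounds on the complexity of mixed-integer programs for stable set and knapsack. arXiv:2308.16711 (2023)

\bibitem{Schoenebeck}
Schoenebeck, G.: Linear level Lasserre lower bounds for certain $k$-CSPs. In: FOCS 2008

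\bibitem{YY}
Yao, A.C., Yao, F.F.: A general approach to $d$-dimensional geometric queries. In: STOC 1985, pp. 163--168

\end{thebibliography}

\appendix

\section{Lower bounds for knapsack, maximum cut and the traveling salesman problem}
\label{secReductions}

Let $H$ be the bounded-degree graph on $n_0$ nodes that Theorem~\ref{thmApprox} gives for $\alpha = 1$.
It has $O(n_0)$ edges.
Say that a problem $(\CV,\CF)$ \emph{encodes} $H$ if one can assign a set $S' \in \CF$ to every stable set $S$ of $H$ so that the following holds.
For all node weights $w \ge 0$ there are weights $w' \in \R^{\CV}$ and a number $\kappa$ with
\[
  w'(S') = w(S) + \kappa \text{ for all stable sets } S, \qquad \opt(w') = \opt(w) + \kappa.
\]
In this case, every semidefinite MIP formulation of $(\CV,\CF)$ is a $1$-approximate formulation for the stable set problem in $H$: take $u_S = u_{S'}$ and $c_w = c_{w'} - \kappa$.
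To complete the proofs of Theorem~\ref{thmMain} and Corollary~\ref{corCutTSP}, it therefore suffices to encode $H$ with $n$ items or nodes, for some $n_0 = \Omega(n)$.
Below we put $\Lambda = w(V(H)) + 1$.

\paragraph{Knapsack.}
We use the instance of Pokutta \& Van Vyve~\cite{PV}, as does~\cite{SSW}.
The items are the nodes of $H$ and its edges $f_1,f_2,\dots$.
The edge $f_j$ has size $a(f_j) = 4^j$, the size of a node is the total size of its incident edges, and the capacity is $B = \sum_j 4^j$.
Further items of size $B+1$ bring the number of items to exactly $n$; they lie in no feasible set.

A set $J$ of nodes and edges has size $\sum_j \iota_j 4^j$, where $\iota_j \in \{0,1,2,3\}$ counts how many of $f_j$ and its two ends belong to $J$.
By the uniqueness of base-$4$ expansions, $a(J) = B$ if and only if $\iota_j = 1$ for all $j$.
This holds exactly for the sets $S'$ that consist of a stable set $S$ and all edges with no end in $S$.
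Extend $w$ by zeros and let $w' = w + \Lambda a$ and $\kappa = \Lambda B$.
Then $w'(S') = w(S) + \kappa$.
Every other feasible set has size at most $B-1$, and hence weight less than $\kappa$.

\paragraph{Maximum cut.}
Consider the complete graph on $V(H) \cup \{0\}$.
Every cut is given by a unique set $U \subseteq V(H)$; let $\xi$ be the characteristic vector of its edges.
Then $\xi_{0v}$ indicates whether $v \in U$, and $\frac12(\xi_{0u} + \xi_{0v} - \xi_{uv})$ indicates whether $u,v \in U$.
So $w(U) - \Lambda\,|E(H[U])|$ is a linear function of $\xi$.
It equals $w(U)$ if $U$ is stable and is negative otherwise.
This gives an encoding with $\kappa = 0$.

\paragraph{Traveling salesman.}
The stable sets of $H$ are the satisfying assignments of a formula with one clause $\neg u \vee \neg v$ for each edge.
Apply the textbook reduction from satisfiability to Hamiltonian cycle, in the linear-size form used in~\cite[Lem.~11]{FMPTW}.
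It produces a graph $H'$ on $O(n_0)$ nodes with a distinguished edge $f_v$ for each $v \in V(H)$, such that the sets $\{v : f_v \in \mathcal C\}$, where $\mathcal C$ ranges over the Hamiltonian cycles of $H'$, are exactly the stable sets of $H$.
The graph $H'$ has a node of degree two, and by subdividing an edge at this node we may assume that it has exactly $n$ nodes.
In $K_n$, give weight $w(v)$ to $f_v$, weight $0$ to the other edges of $H'$, and weight $-\Lambda$ to all remaining edges.
Tours that leave $H'$ have negative weight, so this is an encoding with $\kappa = 0$.

\section{Proof of Lemma~\ref{lemSystem}}
\label{secSystem}

Give each of the $N$ equations four slots, and label all slots independently and uniformly with elements of $[N/100]$.
Fix $T \subseteq E$ with $1 \le j = |T| \le 4\delta N$ and go through its $4j$ slots in some order.
Call a slot a \emph{repeat} if its label has appeared before.
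Whatever the earlier labels are, a slot is a repeat with probability at most $400j/N$.
Hence the probability that some set of size $j$ has more than $3j/2$ repeats is at most
\[
  \Big(\frac{3N}{j}\Big)^{j} \cdot 2^{4j} \cdot \Big(\frac{400j}{N}\Big)^{3j/2}
  = \Big(384000\sqrt{j/N}\Big)^j \le 4^{-j},
\]
provided that $\delta$ is a small enough constant.
These probabilities sum to less than one.
So we can fix a labeling in which every $T$ with $|T| \le 4d$ has at most $3|T|/2$ repeats.
Then at least $4|T| - 2 \cdot \frac32|T| = |T|$ labels appear exactly once among the slots of $T$.

Next, split the slots with a common label into as few groups of size at most $400$ as possible, and let $V$ be the set of all groups.
Then $|V| \le N/100 + 4N/400 = N/50$.
Let $\partial e$ consist of the groups that contain an odd number of slots of $e$.
This gives~(a).
A label that appears exactly once among the slots of $T$ contributes a group to $\partial T$, which gives~(b).

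Finally, choose $b \in \signs^E$ uniformly at random.
By Hoeffding's inequality, a fixed $z$ satisfies more than $0.6N$ equations with probability at most $\exp(-N/50)$.
There are at most $2^{N/50}$ assignments $z$, so some $b$ satisfies~(c). \qed

\end{document}
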